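\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}

\title{Heat kernel entropy and dimension\\ on smooth metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the dimension of a complete weighted manifold $(M^n,g,e^{-f}dv)$ with Bakry--\'Emery curvature bounded below controls its geometry, with no hypothesis on $f$. If $Rc_f\ge g$, the mean squared distance is at most $\pi^2n/4$, and the eigenvalues satisfy $\lambda_k\ge \ln^2(k+1)/(81n)$. The first constant is asymptotically sharp, and the second bound is sharp as $k\to\infty$ up to a universal factor. We also prove a Gromov precompactness theorem, and show that a closed manifold with almost nonnegative $Rc_f$ has virtually nilpotent fundamental group. The proofs use the symmetry of the weighted heat kernel to bound the dissipation of its entropy.
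\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a connected complete Riemannian manifold without boundary, and let $f$ be a smooth function on it. Put $d\nu=e^{-f}dv$ and $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$. We study the Bakry--\'Emery condition
\begin{equation}\label{CD}
Rc_f:=Rc+Hess\,f\ge\rho g,\qquad \rho\in\R,
\end{equation}
also written $CD(\rho,\infty)$. If $\rho>0$, we may rescale so that $\rho=1$. In that case $\nu$ is finite \cite{WWy}, and we normalize $\nu(M)=1$. The spectrum of $-\Delta_f$ is then discrete \cite{HN,CZ}, and we denote it by $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. The model is the Gaussian space $(\R^n,g_E,(2\pi)^{-n/2}e^{-|x|^2/2}dx)$.

The familiar consequences of \eqref{CD}, such as the logarithmic Sobolev and Harnack inequalities, do not involve $n$. Other parts of the theory of Ricci curvature do involve $n$: Myers' theorem, the growth of eigenvalues, Gromov's precompactness theorem and the Margulis lemma. These have been extended to weighted manifolds when $f$ or $\nabla f$ is bounded, or when \eqref{CD} is strengthened to $CD(\rho,N)$ with $N<\infty$; see \cite{Lo,WWy,WZ,DSZZ}. Such hypotheses supply volume doubling, which \eqref{CD} does not. Even hyperbolic space has a weight with $Rc_f\ge g$.

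Milman \cite{Mi} asked how the spectrum under \eqref{CD} compares with the Gaussian spectrum of the same dimension. He observed that round spheres violate the comparison eigenvalue by eigenvalue, and he turned to averaged versions. His general estimate for the heat trace holds at large times and is expressed through the distance function rather than through $n$. This leaves a basic problem.

\medskip
\noindent\textbf{Problem.} \emph{Do $n$ and $\rho$ alone control the size and the spectrum of a weighted manifold satisfying \eqref{CD}? In particular, if $\rho>0$, does $\lambda_k\to\infty$ uniformly over all such manifolds, and do they form a precompact family?}
\medskip

We answer these questions affirmatively. The starting point is the work of B.~Wang and J.~Wang \cite{WW} on Ricci shrinkers. They identify both the forward and the conjugate heat kernel of the associated Ricci flow with the symmetric kernel $H_f(x,y,t)$ of $\Delta_f$. A gradient estimate in the base point therefore becomes an estimate in the other variable, and in \cite[Section 7]{WW} they use this to control the Nash entropy at large times. We observe that, after integration over the base point, this exchange of variables needs neither the soliton equation nor the flow. It also brings in exactly one factor of $n$.

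\begin{theorem}\label{T1}
Suppose $Rc_f\ge g$ and $\nu(M)=1$. Then
\begin{equation}\label{myers}
\int_M\int_M d^2(x,y)\,d\nu(x)d\nu(y)\le\frac{\pi^2}{4}\,n,
\end{equation}
and for every $t>0$,
\begin{equation}\label{info}
\int_M\int_M H_f\ln H_f\,(x,y,t)\,d\nu(x)d\nu(y)\le-\frac n2\ln\left(1-e^{-2t}\right).
\end{equation}
Equality holds in \eqref{info} at some time if and only if $M$ is the Gaussian space.
\end{theorem}

Inequality \eqref{myers} is Myers' theorem in the mean. On the round sphere with $Rc=g$, the mean distance is $\frac\pi2\sqrt{n-1}$, so the left side of \eqref{myers} is at least $\pi^2(n-1)/4$. Hence $\pi^2/4$ is the best constant valid in all dimensions.

Next, let $N(\lambda)$ be the number of $k\ge0$ with $\lambda_k\le\lambda$.

\begin{theorem}\label{T2}
Suppose $Rc_f\ge g$. Then for all $\lambda>0$,
\begin{equation}\label{count}
\ln N(\lambda)\le\min\left\{9\sqrt{n\lambda},\ \ \lambda\ln\left(1+\frac n\lambda\right)+7\lambda\right\}.
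\end{equation}
In particular,
\[
\lambda_k\ge\frac{\ln^2(k+1)}{81\,n}\quad\text{for all }k,\qquad
\sum_{k\ge0}e^{-t\lambda_k}\le2e^{81n/(2t)}\quad\text{for all }t>0.
\]
\end{theorem}

Both terms in \eqref{count} have the right order. On the Gaussian space,
$N(\lambda)=\binom{n+\lambda}{\lambda}\ge(1+n/\lambda)^\lambda$ for integers $\lambda\ge1$. On a weighted hyperbolic space, $\ln N(\lambda)\ge(1-o(1))\sqrt{(n-1)\lambda}$ as $\lambda\to\infty$; see Remark \ref{hyp}. Thus the slowest possible growth of $\lambda_k$ is of order $\ln^2k/n$, far below the Gaussian rate $k^{1/n}$. We have not tried to optimize the constants $9$ and $7$.

For $\rho\in\R$ and $D>0$, let $\mathcal M(n,\rho,D)$ be the class of $n$-dimensional weighted manifolds satisfying \eqref{CD}, $\nu(M)=1$ and $\iint d^2\,d\nu d\nu\le D^2$. It contains all normalized examples of diameter at most $D$. By Theorem \ref{T1}, the condition involving $D$ is automatic when $\rho>0$ and $D^2\ge\pi^2n/(4\rho)$.

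\begin{theorem}\label{T3}
The class $\mathcal M(n,\rho,D)$ is precompact in the Gromov--Prokhorov topology. Every limit measure is concentrated on a set of Hausdorff dimension at most $n$.
\end{theorem}

Lower curvature bounds are known to pass to such limits \cite{GMS}. Theorem \ref{T3} shows that the limits exist. Its analogue for the pointed Gromov--Hausdorff topology is false; see Remark \ref{noGH}.

Finally, the same method gives volume doubling at large scales on the universal cover of a closed manifold.

\begin{theorem}\label{T4}
There are $\varepsilon(n)>0$ and $C(n)$ with the following property. If $M^n$ is closed and
\[
\operatorname{diam}^2(M)\cdot Rc_f\ge-\varepsilon(n)\,g
\]
for some smooth $f$, then $\pi_1(M)$ is virtually nilpotent. More precisely, it has a subgroup of index at most $C(n)$ whose quotient by a finite normal subgroup is nilpotent of step at most $C(n)$.
\end{theorem}

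For constant $f$, the virtual nilpotency was conjectured by Gromov. In that case Kapovitch--Wilking \cite{KW} obtain a nilpotent subgroup of bounded index, without passing to a quotient, and \cite{DSZZ} extends this to finite $N$. We do not obtain that refinement. The point of Theorem \ref{T4} is that $\varepsilon(n)$ does not depend on $f$. To our knowledge, Theorems \ref{T1}--\ref{T4} were not known without an additional hypothesis.

Several ingredients besides the idea from \cite{WW} are borrowed. The pointwise Fisher information bound \eqref{Fx} and the differential inequalities behind Proposition \ref{local} are weighted forms of estimates of Bamler \cite[Sections 4--5]{Ba}; see also Hein--Naber \cite{HN}, and Ge \cite{Ge} for a recent use when $Rc\ge0$. In those settings the entropy dissipation is bounded at every base point, which fails here. Bounding distance by integrated Fisher information is the argument of Otto--Villani \cite{OV}. Averaging entropy over a stationary starting point is a standard device for random walks; see \cite{BDKY}. The last step in the proof of Theorem \ref{T4} is due to Breuillard--Green--Tao \cite{BGT}.

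\subsection*{Organization of the paper}
Section 2 collects the dimension-free facts that we use. In Section 3 we exchange the two variables of $H_f$ and prove the inequalities of Theorem \ref{T1}. Section 4 localizes this argument and shows that the entropy is exponentially integrable. Section 5 contains the eigenvalue estimate, its sharpness and the equality case of Theorem \ref{T1}. Sections 6 and 7 prove Theorems \ref{T3} and \ref{T4}.

\section{Preliminaries}

In this section we assume \eqref{CD} and allow $\nu$ to be infinite. The heat kernel $H=H_f$ with respect to $\nu$ is smooth, positive and symmetric. Moreover,
\[
d\nu_{x,t}(y):=H(x,y,t)\,d\nu(y)
\]
is a probability measure. Write $P_t\varphi(x)=\int\varphi\,d\nu_{x,t}$, and define $\sigma=\sigma(t)>0$ by
\[
\sigma^2(t)=\frac{\rho}{e^{2\rho t}-1},
\]
with $\sigma^2=1/(2t)$ if $\rho=0$. We will use
\begin{align}
\int_0^\infty\sigma\,dt=\frac\pi2,\qquad \int_t^\infty\sigma^2\,ds&=-\frac12\ln(1-e^{-2t})&&\text{if }\rho=1,\label{sig1}\\
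\frac1{2t}\le\sigma^2(t)&\le\frac1{2t}+|\rho|&&\text{if }\rho\le0.\label{sig2}
\end{align}

To a base point $x$ and a time $t>0$ we attach the quantities
\begin{gather*}
\E(x,t)=\int H\ln H\,d\nu(y),\\
\I(x,t)=\int\frac{|\nabla_yH|^2}{H}\,d\nu(y),\qquad
\F(x,t)=\int\frac{|\nabla_xH|^2}{H}\,d\nu(y),\\
m(x,t)=\left(\int d^2(x,y)\,d\nu_{x,t}(y)\right)^{1/2},\qquad
V(x,t)=\int e^{-\sigma^2(t)d^2(x,y)}\,d\nu(y).
\end{gather*}
Apart from its sign and normalization, $\E$ is the weighted Nash entropy of \cite{WW} with the term $\int f\,d\nu_{x,t}$ left out. If $\nu(M)=1$, then $\E\ge0$ and $V\le1$.

\begin{theorem}\label{known}
Under \eqref{CD}, the following hold for $x,y\in M$, $t>0$ and $\varphi\in C_c^\infty(M)$.
\begin{enumerate}
\item[(a)] $|\nabla P_t\varphi|^2\le\sigma^2P_t(\varphi^2)$.
\item[(b)] $\operatorname{Var}_{\nu_{x,t}}(\varphi)\le e^{-2\rho t}\sigma^{-2}\int|\nabla\varphi|^2d\nu_{x,t}$.
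\item[(c)] $(P_t\varphi)^2(x)\le P_t(\varphi^2)(y)\,e^{\sigma^2d^2(x,y)}$.
\item[(d)] The function $\E(x,\cdot)$ is locally absolutely continuous on $(0,\infty)$, and
\[
\partial_t\E=-\I\quad\text{for a.e. }t,\qquad m(x,t)\le\int_0^t\sqrt{\I(x,s)}\,ds.
\]
\end{enumerate}
\end{theorem}

Parts (a) and (b) are the reverse and direct local Poincar\'e inequalities \cite[Theorem 4.7.2]{BGL}. By truncation and cutoff, (b) extends to every smooth $\varphi$ for which its right side is finite. Part (c) is F.-Y.~Wang's Harnack inequality \cite{Wa}; see \cite[Theorem 5.6.1]{BGL}. Part (d) holds because $t\mapsto\nu_{x,t}$ is the Wasserstein gradient flow of the entropy starting from $\delta_x$, with metric speed $\sqrt{\I}$; see \cite{AGS}, and \cite{AGMR} for infinite $\nu$.

The next lemma compares entropy with volume.

\begin{lemma}\label{chain}
For all $x\in M$ and $t>0$,
\[
\E(x,t)\le\ln H(x,x,2t)\le-\ln V(x,t)\le\E(x,t)+\sigma^2m^2(x,t).
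\]
\end{lemma}

\begin{proof}
Since $H(x,x,2t)=\int H\,d\nu_{x,t}$, the first inequality is Jensen's. Multiplying (c) by $e^{-\sigma^2d^2(x,y)}$ and integrating in $y$ gives
\[
(P_t\varphi)^2(x)\,V(x,t)\le\|\varphi\|^2_{L^2(\nu)}.
\]
Taking the supremum over unit $\varphi$ proves the second inequality. The third is Jensen's inequality applied to $V=\int e^{-\sigma^2d^2}H^{-1}d\nu_{x,t}$.
\end{proof}

If $\rho=1$, then $\sigma\to0$ and $V(x,t)\to1$ as $t\to\infty$. Thus $\E(x,t)\to0$, and
\begin{equation}\label{tail}
\E(x,t)=\int_t^\infty\I(x,s)\,ds.
\end{equation}

\section{Fisher information}

The dissipation $\I$ is unbounded in $x$ even on the Gaussian space. Its counterpart $\F$ is always bounded, because it is the trace of a bounded quadratic form on the $n$-dimensional space $T_xM$. By symmetry, the two have the same mean.

\begin{proposition}\label{fisher}
Assume \eqref{CD}. For each unit vector $v\in T_xM$,
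\begin{equation}\label{Fx}
\int\frac{(\partial_vH)^2}{H}\,d\nu(y)\le\sigma^2,\qquad\text{and hence}\qquad\F\le n\sigma^2.
\end{equation}
If $\nu(M)=1$, then
\begin{equation}\label{mean}
\int\I(\cdot,t)\,d\nu\le n\sigma^2(t),\qquad
\|m(\cdot,t)\|_{L^2(\nu)}\le\sqrt n\int_0^t\sigma\,ds.
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$, $t$ and $\chi\in C_c^\infty(M)$ with $0\le\chi\le1$. Apply Theorem \ref{known}(a) to $\varphi(y)=\chi(y)\,\partial_vH/H$. For $a=\int\chi(\partial_vH)^2H^{-1}d\nu$ this gives $a^2\le\sigma^2a$. Letting $\chi\uparrow1$ and summing over an orthonormal basis proves \eqref{Fx}.

Since $H(x,y,t)=H(y,x,t)$, Tonelli's theorem yields
\[
\int\I\,d\nu=\iint\frac{|\nabla_yH|^2}{H}\,d\nu d\nu=\iint\frac{|\nabla_xH|^2}{H}\,d\nu d\nu=\int\F\,d\nu\le n\sigma^2.
\]
The estimate for $m$ follows from Theorem \ref{known}(d) and Minkowski's inequality.
\end{proof}

\begin{theorem}[\textbf{=the inequalities of Theorem \ref{T1}}]
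If $Rc_f\ge g$ and $\nu(M)=1$, then \eqref{myers} and \eqref{info} hold.
\end{theorem}

\begin{proof}
Integrating \eqref{tail} over $M$ and using \eqref{mean} and \eqref{sig1} gives \eqref{info}.

Since $\E(x,t)\to0$, Pinsker's inequality shows that $\nu_{x,t}\to\nu$ in total variation. Therefore
\[
\int d^2(x,y)\,d\nu(y)\le\liminf_{t\to\infty}m^2(x,t).
\]
By \eqref{mean} and \eqref{sig1}, $\int m^2d\nu\le\pi^2n/4$ for all $t$. Fatou's lemma now gives \eqref{myers}.
\end{proof}

\section{Nash entropy}

High eigenfunctions may live where $\nu$ is very small, and there Proposition \ref{fisher} says little. We therefore insert a weight before exchanging the variables.

\begin{proposition}\label{local}
Assume \eqref{CD} and $\nu(M)=1$, and fix $t>0$. Then $\E=\E(\cdot,t)$ belongs to $W^{1,2}_{loc}(M)$, and
\begin{equation}\label{grad}
|\nabla\E|^2\le e^{-2\rho t}\,\I\qquad\text{a.e.}
\end{equation}
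For every bounded $q\in W^{1,2}(\nu)$,
\begin{equation}\label{star}
\int q\,\I\,d\nu=\int q\,\F\,d\nu+\int\langle\nabla q,\nabla\E\rangle\,d\nu.
\end{equation}
\end{proposition}

\begin{proof}
We first check integrability. By Lemma \ref{chain}, $0\le\E\le-\ln V$, so $\E$ is locally bounded. By \eqref{mean}, $\I\in L^1(\nu)$. Theorem \ref{known}(b) gives, for a.e.\ $x$,
\begin{equation}\label{varlog}
\int(\ln H-\E)^2\,d\nu_{x,t}\le e^{-2\rho t}\sigma^{-2}\,\I(x,t).
\end{equation}
Put $\ell=1+\ln H$ and let $K\subset M$ be compact. By \eqref{varlog}, $\ell^2H$ is integrable on $K\times M$. The Cauchy--Schwarz inequality then shows that
\[
H\ln H,\qquad|\nabla_xH|,\qquad|\ell|\,|\nabla_xH|,\qquad|\ell|\,|\nabla_yH|
\]
are all integrable on $K\times M$.

We may therefore differentiate $\int H\,d\nu(y)=1$ and $\E=\int H\ln H\,d\nu(y)$ under the integral sign, in the sense of distributions. For a.e.\ $x$ we obtain $\int\nabla_xH\,d\nu(y)=0$ and
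\begin{equation}\label{dE}
\nabla\E=\int\ell\,\nabla_xH\,d\nu(y)=\int(\ln H-\E)\,\nabla_xH\,d\nu(y).
\end{equation}
Pair \eqref{dE} with a unit vector in the direction of $\nabla\E(x)$. The Cauchy--Schwarz inequality, the directional bound in \eqref{Fx}, and \eqref{varlog} give \eqref{grad}. In particular, $\nabla\E\in L^2(\nu)$.

The kernel satisfies $\Delta_{f,x}H=\partial_tH=\Delta_{f,y}H$. Consequently,
\[
\frac{|\nabla_yH|^2-|\nabla_xH|^2}{H}=(\Delta_{f,y}-\Delta_{f,x})(H\ln H).
\]
Let $q\in C_c^\infty(M)$. By completeness, there are cutoff functions $0\le\chi_j\le1$ with $\chi_j\to1$ and $|\nabla\chi_j|\le1/j$. Multiply the last identity by $q(x)\chi_j(y)$ and integrate by parts:
\[
\iint q\chi_j\frac{|\nabla_yH|^2-|\nabla_xH|^2}{H}
=-\iint q\,\ell\,\langle\nabla\chi_j,\nabla_yH\rangle+\iint\chi_j\,\ell\,\langle\nabla q,\nabla_xH\rangle.
\]
As $j\to\infty$, the first term on the right tends to zero. Dominated convergence and \eqref{dE} give \eqref{star} for this $q$.

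Finally, a bounded $q\in W^{1,2}(\nu)$ is the limit, in $W^{1,2}(\nu)$ and a.e., of uniformly bounded functions in $C_c^\infty(M)$. Since $\I,\F\in L^1(\nu)$ and $\nabla\E\in L^2(\nu)$, identity \eqref{star} passes to the limit.
\end{proof}

When $\rho>0$, the factor in \eqref{grad} is less than one. This lets us use the exponential of the entropy itself as the weight.

\begin{proposition}\label{expint}
If $Rc_f\ge g$ and $\nu(M)=1$, then for every $t>0$,
\[
\int e^{\E(\cdot,t)}\,d\nu\le\exp\left(\frac n2\,\sigma^2(t)\right).
\]
\end{proposition}

\begin{proof}
For $L>0$ and $u\ge0$, let $G(u)=1+\int_0^ue^{\min(s,L)}ds$. Then $G'\le G$ and $G'\le e^L$. Define
\[
q=G'(\E)=e^{\min(\E,L)},\qquad\Phi(t)=\int G(\E(\cdot,t))\,d\nu.
\]
By \eqref{tail} and Tonelli's theorem,
\[
\Phi(t)=1+\int_t^\infty\int q\,\I\,d\nu\,ds.
\]
The double integral is finite by \eqref{mean}. Hence $\Phi$ is locally absolutely continuous and tends to $1$ as $t\to\infty$.

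At each time, $q$ is bounded and belongs to $W^{1,2}(\nu)$. By \eqref{grad},
\[
\langle\nabla q,\nabla\E\rangle\le q\,|\nabla\E|^2\le e^{-2t}q\,\I.
\]
Inserting this into \eqref{star} and using \eqref{Fx}, we get
\[
(1-e^{-2t})\int q\,\I\,d\nu\le n\sigma^2\int q\,d\nu\le n\sigma^2\Phi.
\]
Thus, for a.e.\ $t$,
\[
-(\ln\Phi)'\le\frac{n\,e^{2t}}{(e^{2t}-1)^2}=-\frac n2(\sigma^2)'.
\]
Integrate from $t$ to $\infty$ and let $L\to\infty$.
\end{proof}

The second choice of weight controls the diffusion started from a state of bounded energy.

\begin{proposition}\label{disp}
Suppose $Rc_f\ge g$ and $\nu(M)=1$. Let $0\le w\in W^{1,2}(\nu)$ satisfy $\int w^2d\nu=1$ and $\int|\nabla w|^2d\nu\le\lambda$. Then for every $t>0$,
\[
\left(\int w^2\,m^2(\cdot,t)\,d\nu\right)^{1/2}\le\frac\pi2\sqrt n+2\sqrt\lambda\,(1-e^{-t}).
\]
\end{proposition}

\begin{proof}
Take $q=\min(w,L)^2$ in \eqref{star} at time $s$, and put $y=(\int q\,\I\,d\nu)^{1/2}<\infty$. By \eqref{Fx} and \eqref{grad},
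\[
y^2\le n\sigma^2(s)+2\sqrt\lambda\,e^{-s}y.
\]
Hence $y\le\sqrt n\,\sigma(s)+2\sqrt\lambda\,e^{-s}$. Letting $L\to\infty$ gives the same bound for $(\int w^2\I\,d\nu)^{1/2}$. Now integrate over $s\in(0,t)$, using Theorem \ref{known}(d), Minkowski's inequality and \eqref{sig1}.
\end{proof}

\section{Eigenvalues}

\begin{theorem}[\textbf{=Theorem \ref{T2}}]
If $Rc_f\ge g$, then \eqref{count} and the two consequences stated after it hold.
\end{theorem}

\begin{proof}
Write $N=N(\lambda)$, and let $u_1,\dots,u_N$ be orthonormal eigenfunctions with eigenvalues at most $\lambda$. Set
\[
w=\left(\frac1N\sum_{j=1}^Nu_j^2\right)^{1/2}.
\]
Then $\int w^2d\nu=1$ and $\int|\nabla w|^2d\nu\le\frac1N\sum_j\int|\nabla u_j|^2d\nu\le\lambda$.

Fix $t>0$. Bessel's inequality for $H(x,\cdot,t)$ and Lemma \ref{chain} give
\[
Ne^{-2\lambda t}w^2(x)\le H(x,x,2t)\le\exp\left(\E(x,t)+\sigma^2m^2(x,t)\right).
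\]
Multiply by $e^{-\sigma^2m^2}$ and integrate. Applying Jensen's inequality for the probability measure $w^2d\nu$, and then Proposition \ref{expint}, we find
\[
Ne^{-2\lambda t}\exp\left(-\sigma^2\int w^2m^2d\nu\right)\le\int e^{\E}d\nu\le e^{n\sigma^2/2}.
\]
Proposition \ref{disp} therefore yields
\[
\ln N\le2\lambda t+8\lambda\sigma^2(1-e^{-t})^2+\frac{\pi^2+1}{2}\,n\sigma^2.
\]
Put $a=e^{2t}-1=\sigma^{-2}$, which can be any positive number. We have
\[
\sigma^2(1-e^{-t})^2=e^{-2t}\tanh\frac t2\le\frac t2e^{-2t},\qquad\frac{\pi^2+1}{2}<\frac{11}2.
\]
It follows that
\begin{equation}\label{master}
\ln N\le\lambda\ln(1+a)+2\lambda\,\frac{\ln(1+a)}{1+a}+\frac{11n}{2a}.
\end{equation}
The right side is at most $3\lambda a+11n/(2a)$, whose minimum over $a$ is $\sqrt{66n\lambda}<9\sqrt{n\lambda}$. Alternatively, take $a=n/\lambda$ and use $\ln(1+a)/(1+a)\le1/e$. This gives the second bound in \eqref{count}.

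The lower bound for $\lambda_k$ follows from $k+1\le N(\lambda_k)$. For the trace, use
\[
\sum_ke^{-t\lambda_k}=t\int_0^\infty e^{-t\lambda}N(\lambda)\,d\lambda,\qquad 9\sqrt{n\lambda}\le\frac{t\lambda}2+\frac{81n}{2t}.\qedhere
\]
\end{proof}

\begin{remark}[Sharpness]\label{hyp}\upshape
Let $n\ge2$ and let $M$ be hyperbolic space scaled so that $Rc=-g$. Take $f=r^2+\mathrm{const}$, where $r=d(p,\cdot)$. Hessian comparison gives $Hess\,f\ge2g$, so $Rc_f\ge g$. For $\psi\in C_c^\infty(M)$ and $u=e^{f/2}\psi$, we have $\int u^2d\nu=\int\psi^2dv$ and
\[
\int|\nabla u|^2d\nu=\int\left(|\nabla\psi|^2+\left(\tfrac14|\nabla f|^2-\tfrac12\Delta f\right)\psi^2\right)dv\le\int\left(|\nabla\psi|^2+r^2\psi^2\right)dv.
\]
For large $R$, the ball $B(p,R)$ contains at least $c(n)e^{\sqrt{n-1}R}$ disjoint unit balls. Place a copy of a fixed bump function in each of them. The min-max principle gives
\[
N\left(R^2+C(n)\right)\ge c(n)\,e^{\sqrt{n-1}R}.
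\]
Hence $\lambda_k\le(1+o(1))\ln^2k/(n-1)$ as $k\to\infty$. In particular, the heat trace of this space exceeds the Gaussian trace $(1-e^{-t})^{-n}$ for small $t$, although the entropy comparison \eqref{info} holds.
\end{remark}

We can now complete the proof of Theorem \ref{T1}. We use the theorem of Cheng--Zhou \cite{CZ}: if $Rc_f\ge g$, then $\lambda_1\ge1$, and equality forces $M$ to be the product of the Gaussian line with a weighted manifold $M'$ that again satisfies $Rc_f\ge g$.

\begin{proposition}[\textbf{=the equality case of Theorem \ref{T1}}]
Equality holds in \eqref{info} at some time if and only if $M$ is the Gaussian space.
\end{proposition}

\begin{proof}
On the Gaussian space, Mehler's formula gives
\[
\E(x,t)=\tfrac12e^{-2t}(|x|^2-n)-\tfrac n2\ln(1-e^{-2t}),
\]
so equality holds for all $t$.

Conversely, suppose equality holds at $t_0$. By \eqref{tail} and \eqref{mean}, it holds for all $t\ge t_0$. Lemma \ref{chain} and the inequality $\ln z\le z-1$ then give
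\[
\frac n2e^{-2t}\le\int\E(\cdot,t)\,d\nu\le\int H(x,x,2t)\,d\nu(x)-1=\sum_{k\ge1}e^{-2t\lambda_k}.
\]
The series converges by Theorem \ref{T2}. If $\lambda_1>1$, its sum is $o(e^{-2t})$, which is impossible. Hence $\lambda_1=1$ and $M=\R\times M'$. The left side of \eqref{info} is additive under products, so $M'$ attains equality in dimension $n-1$. Induction on $n$ finishes the proof.
\end{proof}

\section{Compactness}

We use the criterion of Greven--Pfaffelhuber--Winter \cite[Proposition 7.1]{GPW}. A family of metric probability spaces is precompact in the Gromov--Prokhorov topology provided that:
\begin{enumerate}
\item[(i)] the laws of $d(x,y)$ under $\nu\otimes\nu$ are tight;
\item[(ii)] for each $\varepsilon>0$ there is $\delta>0$ such that every member of the family satisfies $\nu\{x:\nu(B(x,\varepsilon))<\delta\}\le\varepsilon$.
\end{enumerate}
A convergent sequence and its limit can be embedded isometrically in one complete separable metric space so that the measures converge weakly \cite{GPW,GMS}.

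Decreasing $\rho$ only enlarges $\mathcal M(n,\rho,D)$, so we assume $\rho\le0$. In this section, $C$ denotes constants depending only on $n$, $\rho$ and $D$. The following estimate takes the place of the Bishop--Gromov inequality.

\begin{lemma}\label{BG}
Let $M\in\mathcal M(n,\rho,D)$ and let $q:M\to[0,1]$ be $L$-Lipschitz. Then for $0<t\le1$,
\begin{equation}\label{bg}
\int q\,\ln\frac1{V(\cdot,t)}\,d\nu\le\frac n2\ln\frac1t\int q\,d\nu+C(1+L).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{chain} and Jensen's inequality give $\int\E(\cdot,1)\,d\nu\le\sigma^2(1)D^2$. For $s\le1$, Propositions \ref{fisher} and \ref{local} give
\[
\int q\,\I(\cdot,s)\,d\nu\le n\sigma^2(s)\int q\,d\nu+Le^{|\rho|}\sqrt n\,\sigma(s).
\]
Integrating over $s\in(t,1)$ and using \eqref{sig2}, we obtain
\[
\int q\,\E(\cdot,t)\,d\nu\le\frac n2\ln\frac1t\int q\,d\nu+C(1+L).
\]
Moreover, $\sigma^2(t)\int m^2(\cdot,t)\,d\nu\le C$ by \eqref{mean} and \eqref{sig2}. The last inequality of Lemma \ref{chain} now gives \eqref{bg}.
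\end{proof}

\begin{theorem}[\textbf{=Theorem \ref{T3}}]
The class $\mathcal M(n,\rho,D)$ is precompact, and each limit measure is concentrated on a set of Hausdorff dimension at most $n$.
\end{theorem}

\begin{proof}
Condition (i) follows from the second moment bound. For (ii), take $q=1$ in \eqref{bg}. Since $V\le1$, Markov's inequality shows that, outside a set of measure at most $\varepsilon$,
\[
V(x,t)\ge2\delta(t):=\exp\left(-\frac1\varepsilon\left(\frac n2\ln\frac1t+C\right)\right).
\]
On the other hand, \eqref{sig2} gives $V(x,t)\le\nu(B(x,\varepsilon))+e^{-\varepsilon^2/(2t)}$. As $\delta(t)$ is a constant multiple of a power of $t$, we can choose $t=t(\varepsilon,n,\rho,D)$ with $e^{-\varepsilon^2/(2t)}\le\delta(t)$. This proves (ii), and hence precompactness.

Now suppose that $\nu_i\to\nu_\infty$ weakly in a common space $Z$. Define $V_i(z,t)$ and $V_\infty(z,t)$ for all $z\in Z$ by the same formula as before. For fixed $t$, the functions $V_i$ are uniformly Lipschitz and converge pointwise to $V_\infty$. For each $A>0$, the bounded functions $\min(-\ln V_i,A)$ therefore have the same two properties. Letting $i\to\infty$ and then $A\to\infty$ shows that \eqref{bg} holds for $\nu_\infty$ and every Lipschitz $q:Z\to[0,1]$.

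Put
\[
\theta(z)=\liminf_{t\to0}\frac{2\ln V_\infty(z,t)}{\ln t}\ge0.
\]
Divide \eqref{bg} by $\frac12\ln\frac1t$ and apply Fatou's lemma. We get $\int q\theta\,d\nu_\infty\le n\int q\,d\nu_\infty$ for all such $q$. Hence $Z_0=\{\theta\le n\}$ has full measure.

Fix $a>n$ and $z\in Z_0$. Suppose that $\nu_\infty(B(z,r))\le r^a$ for all small $r$. Then $\nu_\infty(B(z,r))\le C_zr^a$ for all $r$, so
\[
V_\infty(z,t)=\int_0^\infty2\sigma^2r\,e^{-\sigma^2r^2}\nu_\infty(B(z,r))\,dr\le C_z'\,t^{a/2}.
\]
This forces $\theta(z)\ge a$, a contradiction. Thus each point of $Z_0$ is the center of arbitrarily small balls with $\nu_\infty(B(z,r))>r^a$. By the $5r$-covering lemma, $Z_0$ has finite $a$-dimensional Hausdorff measure. Since $a>n$ is arbitrary, the proof is complete.
\end{proof}

\begin{remark}\label{noGH}\upshape
One cannot avoid discarding sets of small measure. For $n\ge2$ and $\Lambda\ge1$, hyperbolic space with $Rc=-\Lambda g$ and $f=\Lambda r^2+\mathrm{const}$ satisfies $Rc_f\ge g$. As $\Lambda\to\infty$, its unit ball contains arbitrarily many disjoint balls of radius $1/4$. So no subsequence converges in the pointed Gromov--Hausdorff topology to a proper space.
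\end{remark}

\section{Fundamental group}

We need the following result of Breuillard--Green--Tao \cite[Corollary 11.2]{BGT}.

\begin{theorem}\label{BGT}
For each $K\ge1$ there is an integer $K'\ge1$ with the following property. Let $\Gamma$ be generated by a finite symmetric set $S$ containing the identity. Suppose that a finite set $A\subset\Gamma$ satisfies $|A^2|\le K|A|$ and $S^{K'}\subset A$. Then there are a finite normal subgroup $F$ and a subgroup $\Gamma_1\supset F$ such that $\Gamma_1/F$ is nilpotent. The index of $\Gamma_1$ and the step of $\Gamma_1/F$ are bounded in terms of $K$. In particular, $\Gamma$ is virtually nilpotent.
\end{theorem}

The set $A$ will come from a doubling ball in the universal cover.

\begin{proposition}\label{doubling}
Let $M^n$ be closed, with $Rc_f\ge-\varepsilon g$ for some $\varepsilon>0$. Let $\tilde\nu$ be the lift of $\nu$ to the universal cover $\tilde M$, and put $r=\sqrt{(6n+1)/\varepsilon}$. Then there is $x\in\tilde M$ such that
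\[
\tilde\nu(B(x,3r))\le K\,\tilde\nu(B(x,r)),\qquad K=2e^{27(6n+1)}.
\]
\end{proposition}

\begin{proof}
Normalize $\nu(M)=1$, and form $H,\E,\I,\F,m,V$ on $\tilde M$ with $\rho=-\varepsilon$. The last five are invariant under the deck group $\Gamma$, so they descend to $M$.

Let $\Omega$ be a Borel fundamental domain. The function $Q(x,y)=|\nabla_xH|^2/H$ is invariant under the diagonal action of $\Gamma$. By the symmetry of $H$,
\[
\int_M\F\,d\nu=\sum_{\gamma\in\Gamma}\int_\Omega\int_\Omega Q(x,\gamma y)
=\sum_{\gamma\in\Gamma}\int_\Omega\int_\Omega Q(\gamma^{-1}x,y)=\int_M\I\,d\nu.
\]
Together with \eqref{Fx} and Theorem \ref{known}(d), this shows that both estimates in \eqref{mean} remain valid, with the integrals taken over $M$.

Take $t=1/(4\varepsilon)$ and put
\[
a=\sigma^2(t)=\frac{\varepsilon}{1-e^{-1/2}},\qquad b=\sigma^2(4t)=\frac{\varepsilon}{1-e^{-2}}.
\]
Then $a\le3\varepsilon$ and $a-b\ge\varepsilon$. By Lemma \ref{chain},
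\[
\ln\frac{V(x,4t)}{V(x,t)}\le\E(x,t)-\E(x,4t)+a\,m^2(x,t)=\int_t^{4t}\I(x,s)\,ds+a\,m^2(x,t).
\]
Since $\sigma$ is decreasing, \eqref{mean} and \eqref{sig2} show that the mean of the right side over $M$ is at most
\[
3tna+na\left(\sqrt{2t}+\sqrt\varepsilon\,t\right)^2\le\frac94n+3n<6n.
\]
So there is a point $x$ with $V(x,4t)\le e^{6n}V(x,t)$. At this point,
\[
\int_{\tilde M\setminus B(x,r)}e^{-a\,d^2(x,y)}d\tilde\nu(y)\le e^{-(a-b)r^2}V(x,4t)\le e^{-1}V(x,t).
\]
It follows that $V(x,t)\le2\tilde\nu(B(x,r))$. Finally,
\[
\tilde\nu(B(x,3r))\le e^{9ar^2}V(x,t)\le2e^{27(6n+1)}\,\tilde\nu(B(x,r)).\qedhere
\]
\end{proof}

\begin{theorem}[\textbf{=Theorem \ref{T4}}]
If $M^n$ is closed and $\operatorname{diam}^2(M)\cdot Rc_f\ge-\varepsilon(n)g$, then $\pi_1(M)$ satisfies the conclusion of Theorem \ref{BGT}, with bounds depending only on $n$.
\end{theorem}

\begin{proof}
Rescale so that $\operatorname{diam}(M)=1$, and normalize $\nu(M)=1$. Take $K=K(n)$ from Proposition \ref{doubling} and $K'$ from Theorem \ref{BGT}. Choose $\varepsilon(n)$ so small that $r>3K'$, and let $x$ be the point given by Proposition \ref{doubling}. Put
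\[
\Gamma(s)=\{\gamma\in\pi_1(M):d(x,\gamma x)\le s\}.
\]
The closed ball $\bar B(x,1)$ contains a fundamental domain, and each of its translates has measure one. Therefore
\[
\tilde\nu(B(x,s))\le|\Gamma(s+1)|,\qquad|\Gamma(s)|\le\tilde\nu(\bar B(x,s+1)).
\]
Set $A=\Gamma(r+1)$. Since $r>3$,
\[
|A^2|\le|\Gamma(2r+2)|\le\tilde\nu(B(x,3r))\le K\,\tilde\nu(B(x,r))\le K|A|.
\]
The set $S=\Gamma(3)$ is finite and symmetric, and it contains the identity. It generates $\pi_1(M)$ because $\operatorname{diam}(M)=1$. As $S^{K'}\subset\Gamma(3K')\subset A$, Theorem \ref{BGT} applies.
\end{proof}

\end{document}
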